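\documentclass[reqno,a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\te}{\tilde{e}}
\newcommand{\remend}{\hfill$\blacksquare$}

\title{Partial Balayage and the Lieb--Oxford Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Lieb--Oxford inequality in $\R^3$ is proved with the constant
$\frac{9}{10}(4\pi/3)^{1/3}=1.45079\ldots$, which Lieb and Narnhofer obtained for a uniform
background. The density is arbitrary and there is no gradient correction. The previous bound was
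$1.58$, and since the optimal constant is at least $1.4442$, it is now known to within half a
percent. The corresponding inequality holds in every dimension $n\geq 3$.

In the proof each point charge is replaced by its partial balayage onto the density. The energy of
the resulting harmonic balls is estimated, with the best constant, by means of Laplacian growth and
a higher-dimensional analogue of Suita's inequality.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

The mean electrostatic energy of $N$ equal point charges, placed at random in space, is often
approximated by the energy of their mean density $\rho$. The error is called the indirect energy. It
is negative when the charges manage to avoid each other, and E.H.~Lieb \cite{Lieb} showed that in
$\R^3$ it is always bounded from below by
\begin{equation}\label{LOintro}
-C\int_{\R^3}\rho^{4/3}\,dx,
\end{equation}
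where $C$ depends neither on $N$ nor on the law of the charges. This estimate, now known as the
Lieb--Oxford inequality, is one of the basic exact constraints in density functional theory. The value
of $C$ enters widely used approximate functionals, for example that of \cite{PBE}.

Lieb's constant $8.52$ was lowered to $1.68$ by Lieb and S.~Oxford \cite{LO}, to $1.64$ by
G.K.-L.~Chan and N.C.~Handy \cite{CH}, and to $1.58$ by M.~Lewin, Lieb and R.~Seiringer
\cite{LLS22}. The last two values rest on numerical optimization, and $1.58$ is the best upper bound
that we know of. In the other direction, the body-centred cubic crystal shows that $C\geq 1.4442$
\cite{CP,LLS19}, and it has been conjectured that the uniform electron gas is the extremal case
\cite{OC,RPCP}.

For point charges in a uniform background, Lieb and H.~Narnhofer \cite{LN} proved already in 1975 a
bound of the form (\ref{LOintro}) with
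\begin{equation}\label{LNconstant}
C=\frac{9}{10}\Big(\frac{4\pi}{3}\Big)^{1/3}=1.45079\ldots.
\end{equation}
R.~Benguria, G.~Bley, M.~Loss \cite{BBL} and Lewin, Lieb \cite{LL} reached this number for general
densities, but only with additional terms containing derivatives of $\rho$. Whether such terms are
needed has remained open. Our purpose is to show that they are not: the Lieb--Oxford inequality
holds with the constant (\ref{LNconstant}) for every density (Theorem~\ref{thm:main}). This does not
identify the optimal constant, but it shortens the interval known to contain it from $[1.4442,\,1.58]$
to $[1.4442,\,1.4508]$.

The earlier bounds start from an idea of L.~Onsager \cite{Onsager}, by which each charge is spread
into a spherically symmetric cloud. The symmetry serves to keep the potential of the cloud below that
of the point charge. Partial balayage, in the form developed by B.~Gustafsson and J.~Roos \cite{GR}
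for arbitrary prescribed densities, produces clouds which have this property and whose density is
$\rho$ itself. They occupy harmonic balls, which are in general far from round. We prove a sharp
estimate for the energy of these clouds (Theorem~\ref{thm:energy}). Its main ingredient is an
inequality for the regular part of a Green's function (Theorem~\ref{thm:suita}), whose counterpart
in the plane was conjectured by N.~Suita \cite{Suita} and proved by Z.~B{\l}ocki \cite{Blocki}.

Section~\ref{sec:indirect} contains the background and the statement of the main theorem. In
Section~\ref{sec:balayage} we sweep a charge $s$ at a point $x$ onto the density, and reduce the
problem to an estimate for the energy $e(x,s)$ gained in this process. Increasing $s$ gives a
Laplacian growth of the harmonic ball. In Section~\ref{sec:growth} the growth is smoothed, so that
the energy can be differentiated twice in $x$ and $s$, and in Section~\ref{sec:suita} the two kinds of
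second derivatives are compared. The outcome is a differential inequality of wave type, with $s$ as
time, which is integrated in Section~\ref{sec:energy}. The proof is completed in
Section~\ref{sec:proof}, and Section~\ref{sec:examples} discusses sharpness.

We have drawn on several sources besides those already mentioned. Partial balayage and harmonic
balls go back to work of M.~Sakai, B.~Gustafsson, H.~Shahgholian, T.~Sj\"odin and others, see
\cite{Sakai,GS,SS}. Lieb, N.~Rougerie and J.~Yngvason \cite{LRY} used screening regions, which are
instances of partial balayage, for the planar Coulomb gas, and partial balayage has recently led to
other inequalities in \cite{OSS,Deng}. The weighted identity in Section~\ref{sec:suita} is inspired by
the $L^2$ methods of T.~Ohsawa, K.~Takegoshi \cite{OT} and B.~Berndtsson, L.~Lempert \cite{BL}, and
by O.~Hijazi's estimate for the Dirac operator \cite{Hijazi}. No theorem from these works is used
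in the proofs.

\subsection{Notations and conventions}\label{sec:notations}

\begin{itemize}

\item $n\geq 3$: the dimension. Integrals without a specified domain are over $\R^n$.

\item $\omega$: the volume of the unit ball in $\R^n$.

\item $\Gamma(x)=|x|^{2-n}$, so that $-\Delta\Gamma=c\,\delta_0$ with $c=n(n-2)\omega$.

\item $U^\mu=\Gamma*\mu$: the potential of $\mu$, taken componentwise if $\mu$ is vector valued.

\item $\E(\mu,\nu)=\int U^\mu\,\nu$, $\ \E(\mu)=\E(\mu,\mu)$.

\item $q=n/(n-2)$, $\ \theta=2/n=1-1/q$. The exponents $1+1/q$ and $q+1$ are conjugate. For $n=3$
they are $4/3$ and $4$.

\item $\|\cdot\|_r$: the norm in $L^r(\R^n)$.

\item $C_0(\R^n)$: continuous functions tending to zero at infinity.

\item $A$: a constant whose value is immaterial and may change from line to line.

\item $C_n$: the Lieb--Narnhofer constant in dimension $n$,
\[
C_n=\frac{\omega^{1/q}}{\theta(1+\theta)}=\frac{n^2}{2(n+2)}\,\omega^{1-2/n}.
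\]
For $n=3$ this is (\ref{LNconstant}).

\end{itemize}

\section{Potential theory and the indirect energy}\label{sec:indirect}

Two classical facts about the energy will be needed, see \cite[Theorems~4.3 and 9.8]{LiebLoss}. For
real $\mu\in L^{2n/(n+2)}$,
\begin{equation}\label{HLS}
0\leq \E(\mu)\leq A\,\|\mu\|_{2n/(n+2)}^2,
\end{equation}
and $\E(\mu)=0$ only if $\mu=0$. We also recall that if $|\nu|\leq 1$ and $\nu$ is supported in a fixed
compact set, then $U^\nu$ is continuously differentiable and
\begin{equation}\label{decay}
|U^\nu(x)|\leq A(1+|x|)^{2-n},\qquad |\nabla U^\nu(x)|\leq A(1+|x|)^{1-n}.
\end{equation}
By the Arzel\`a--Ascoli theorem these potentials form a relatively compact subset of $C_0(\R^n)$.

Let $P$ be a Borel probability measure on $(\R^n)^N$, $N\geq1$. We say that $P$ has \emph{density}
$\rho$ if the sum of its $N$ marginals is $\rho\,dx$. In particular $\int\rho=N$. If also
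$\rho\in L^{1+1/q}$, then $\E(\rho)$ is finite by (\ref{HLS}), because $1<2n/(n+2)<1+1/q$. The
\emph{indirect energy} of $P$ is then
\[
I(P)=\int\sum_{i<j}\Gamma(x_i-x_j)\,dP(x_1,\dots,x_N)-\frac12\,\E(\rho).
\]
For a quantum state one takes for $P$ the distribution of the positions of the particles.

\begin{theorem}\label{thm:main}
Let $n\geq 3$, $N\geq 1$, and let $P$ be a probability measure on $(\R^n)^N$ with density
$\rho\in L^{2-2/n}(\R^n)$. Then
\begin{equation}\label{main}
I(P)\geq -C_n\int\rho^{2-2/n}\,dx.
\end{equation}
In particular, in $\R^3$,
\[
\int\sum_{i<j}\frac{dP}{|x_i-x_j|}-\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy
\geq-\frac{9}{10}\Big(\frac{4\pi}{3}\Big)^{1/3}\int\rho^{4/3}\,dx .
\]
\end{theorem}

Until Section~\ref{sec:proof} we work with a fixed function $\sigma\in C_c^\infty(\R^n)$,
$\sigma\geq0$, which in the end will be an approximation of $\rho$.

\section{Partial balayage of point charges}\label{sec:balayage}

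\subsection{Harmonic balls}

Let $x\in\R^n$ and $s>0$. We wish to sweep the charge $s\delta_x$ to a density $\nu\leq\sigma$ in
such a way that the energy of $s\delta_x-\nu$ is as small as possible. That energy is infinite, but the
infinite part does not depend on $\nu$. Discarding it, we are led to maximize
\[
Q_{x,s}(\nu)=s\,U^\nu(x)-\frac12\,\E(\nu)
\]
over the measurable functions $\nu$ with $0\leq\nu\leq\sigma$. These form a convex and weak$^*$
compact subset of $L^\infty$, on which $Q_{x,s}$ is weak$^*$ continuous and strictly concave. Hence
there is exactly one maximizer.

\begin{definition}\label{def:balayage}
The maximizer $\nu$ is the \emph{partial balayage} of $s\delta_x$ to $\sigma$, written
${\rm Bal}(s\delta_x,\sigma)$. The maximum value is denoted by
\[
e(x,s)=\max_{0\leq\nu\leq\sigma}Q_{x,s}(\nu).
\]
\end{definition}

By (\ref{decay}), $e$ is continuous in $x$, and clearly $0\leq e(x,s)\leq sU^\sigma(x)$. To any
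admissible $\nu$ we associate the potential
\begin{equation}\label{u}
u=s\,\Gamma(\cdot-x)-U^\nu .
\end{equation}
For a second admissible density $\nu'$ we then have
\begin{equation}\label{expansion}
Q_{x,s}(\nu')=Q_{x,s}(\nu)+\int u\,(\nu'-\nu)-\frac12\,\E(\nu'-\nu).
\end{equation}
This gives the complementarity system which is familiar from \cite{GS,GR}.

\begin{lemma}\label{lem:complementarity}
An admissible $\nu$ equals ${\rm Bal}(s\delta_x,\sigma)$ if and only if
\begin{equation}\label{complementarity}
u\geq0,\qquad \int u\,(\sigma-\nu)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{expansion}) and convexity of the admissible set, $\nu$ is the maximizer if and only if
$\int u\,(\nu'-\nu)\leq0$ for all admissible $\nu'$. This means that $\nu=\sigma$ a.e.\ on $\{u>0\}$
and $\nu=0$ a.e.\ on $\{u<0\}$. In that case $u$ is harmonic in the open set $\{u<0\}$, and it tends
to zero at the boundary of this set and at infinity. So the set is empty, and
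(\ref{complementarity}) follows. The converse is immediate.
\end{proof}

\begin{remark}
The set $\{u>0\}$ is the \emph{harmonic ball} with centre $x$ relative to $\sigma$, and $\nu=\sigma$
in it. Since $\sigma$ has compact support, the ball may be unbounded and some of the charge may
escape to infinity. This possibility in dimension $n\geq 3$ is discussed in \cite{GR}. It does no harm
below. \remend
\end{remark}

\subsection{Onsager's lemma with harmonic balls}

\begin{proposition}\label{prop:onsager}
For any points $x_1,\dots,x_N\in\R^n$,
\begin{equation}\label{onsager}
\sum_{i<j}\Gamma(x_i-x_j)\geq\sum_{i=1}^N\big(U^\sigma(x_i)-e(x_i,1)\big)-\frac12\,\E(\sigma).
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu_i={\rm Bal}(\delta_{x_i},\sigma)$, and let $u_i$ be the corresponding potential. Using first
$u_i\geq0$ and then $u_j\geq0$ we get
\[
\Gamma(x_i-x_j)\geq U^{\nu_i}(x_j)=\int\Gamma(\cdot-x_j)\,\nu_i\geq\E(\nu_i,\nu_j).
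\]
We sum over $i<j$ and use $\E(\sum_i\nu_i-\sigma)\geq0$. This gives
\[
\sum_{i<j}\Gamma(x_i-x_j)\geq\frac12\,\E\Big(\sum_i\nu_i\Big)-\frac12\sum_i\E(\nu_i)
\geq\sum_i\Big(\E(\nu_i,\sigma)-\frac12\,\E(\nu_i)\Big)-\frac12\,\E(\sigma).
\]
By (\ref{complementarity}),
\[
\E(\nu_i,\sigma)=U^\sigma(x_i)-\int u_i\,\sigma=U^\sigma(x_i)-\int u_i\,\nu_i
=U^\sigma(x_i)-U^{\nu_i}(x_i)+\E(\nu_i).
\]
Hence the $i$th term of the last sum equals $U^\sigma(x_i)-e(x_i,1)$.
\end{proof}

It remains to estimate $e(\cdot,1)$ in $L^{q+1}$.

\section{Smoothed Laplacian growth}\label{sec:growth}

As $s$ increases, the harmonic ball expands by Laplacian growth. Its boundary may develop
singularities, and to avoid these we smooth the relation between $\nu$ and $u$.

Fix $\varepsilon>0$ and a nondecreasing function $\beta\in C^\infty(\R)$ with $\beta=0$ on
$(-\infty,0]$ and $\beta=1$ on $[\varepsilon,\infty)$. In this section $\nu$ and $u$ denote the
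solution of
\begin{equation}\label{smoothed}
\nu=\sigma\,\beta(u),\qquad u=s\,\Gamma(\cdot-x)-U^\nu .
\end{equation}
The dependence on $\varepsilon$ is not written out. We set
\[
W=\sigma\,\beta'(u)\geq 0.
\]

\begin{lemma}\label{lem:smooth}
For every $x\in\R^n$ and $s>0$ the problem (\ref{smoothed}) has a unique solution. It satisfies
$u\geq0$, $\int\nu\leq s$ and $W\in C_c^\infty(\R^n\setminus\{x\})$. The map $(x,s)\mapsto\nu\in
L^\infty$ is smooth, and $\nu=\sigma$ in a neighbourhood of $x$ which can be chosen locally
independent of $(x,s)$.
\end{lemma}

\begin{proof}
In terms of $\varphi=U^\nu$ the problem is to find a fixed point in $C_0(\R^n)$ of
\[
T_{x,s}(\varphi)=U^{\sigma\beta(s\Gamma(\cdot-x)-\varphi)}.
\]
This map is continuous and has relatively compact range, so Schauder's theorem gives a solution.
Two solutions satisfy
\[
\E(\nu_1-\nu_2)=-\int\sigma\,(u_1-u_2)\big(\beta(u_1)-\beta(u_2)\big)\leq0,
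\]
hence they coincide. Since $\nu=0$ on $\{u<0\}$, that set is empty, as in
Lemma~\ref{lem:complementarity}. Multiplying $u(y)\geq0$ by $|y|^{n-2}$ and letting $y\to\infty$
gives $\int\nu\leq s$.

Given $(x_0,s_0,\varphi_0)$, there is a ball around $x_0$ in which
$s\Gamma(\cdot-x)-\varphi>\varepsilon$ for all nearby $(x,s,\varphi)$. Outside this ball
$\Gamma(\cdot-x)$ depends smoothly on $x$. Thus $\sigma\beta(s\Gamma(\cdot-x)-\varphi)$ is a smooth
function of $(x,s,\varphi)$ with values in $L^\infty$, and it equals $\sigma$ in the ball. At the
solution, the derivative of $\varphi-T_{x,s}(\varphi)$ with respect to $\varphi$ is
$h\mapsto h+U^{Wh}$, a compact perturbation of the identity. If $h+U^{Wh}=0$, then
$\int Wh^2+\E(Wh)=0$, so $Wh=0$ and $h=0$. The derivative is therefore invertible, and the implicit
function theorem gives the smooth dependence. Finally $W=0$ near $x$, and $u$ is smooth away from
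$x$ by elliptic regularity.
\end{proof}

Put $g=\partial_su$ and $v=s^{-1}\nabla_xu$. Differentiation of (\ref{smoothed}) gives
$\partial_s\nu=Wg$, $\nabla_x\nu=sWv$, and
\begin{equation}\label{linearized}
g=\Gamma(\cdot-x)-U^{Wg},\qquad v=-(\nabla\Gamma)(\cdot-x)-U^{Wv}.
\end{equation}
So $g$ is the Green's function of $-\Delta+cW$ with pole at $x$, and the components of $v$ are the
corresponding dipole solutions. Their regular parts at the pole define two numbers,
\begin{equation}\label{HK}
H=U^{Wg}(x),\qquad K=-\int\nabla\Gamma(y-x)\cdot v(y)\,W(y)\,dy .
\end{equation}
The smoothed version of the energy $e$ is
\[
\te(x,s)=Q_{x,s}(\nu)-\int\sigma\,b(u),\qquad\text{where }\ b(t)=\int_0^t\tau\beta'(\tau)\,d\tau .
\]
Note that $b\geq0$ and that $b$ is constant on $[\varepsilon,\infty)$. We also write
\[
p(x,s)=U^\nu(x)\geq 0 .
\]

\begin{lemma}\label{lem:variation}
The function $\te$ is smooth on $\R^n\times(0,\infty)$, and
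\begin{equation}\label{variation}
\partial_s\te=p,\qquad \partial_sp=H,\qquad \Delta_x\te=-c\,s\,\sigma(x)+s^2K .
\end{equation}
With $A$ depending only on $n$ and $\sigma$,
\begin{equation}\label{bounds}
p(x,s)\leq A\,s^{\theta}(1+|x|)^{2-n},\qquad |\nabla_x\te(x,s)|\leq A\,s\,(1+|x|)^{1-n}.
\end{equation}
Moreover,
\begin{equation}\label{compare}
e(x,s)\leq\int_0^sp(x,\tau)\,d\tau+\varepsilon\,\|\sigma\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Write $U^\nu(x)=U^\sigma(x)-\int\Gamma(x-y)(\sigma-\nu)(y)\,dy$. The density $\sigma-\nu$ vanishes
near $x$ and $b(u)$ is constant there. Hence Lemma~\ref{lem:smooth} shows that $p$ and $\te$ are
smooth and justifies the following differentiations.

Let a dot denote differentiation with respect to $s$ or a coordinate of $x$. The terms in the
derivative of $\te$ which come from the variation of $\nu$ and of $b(u)$ add up to
\[
\int\big(s\Gamma(\cdot-x)-U^\nu\big)\,\dot\nu-\int\sigma\,u\,\beta'(u)\,\dot u=0 .
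\]
Only the explicit dependence of $Q_{x,s}$ on $(x,s)$ remains, so
\[
\partial_s\te=U^\nu(x),\qquad\nabla_x\te=s\,(\nabla U^\nu)(x).
\]
We differentiate once more and insert $\partial_s\nu=Wg$, $\nabla_x\nu=sWv$ and
$(\Delta U^\nu)(x)=-c\,\sigma(x)$. Since $\nabla\Gamma$ is odd, this gives (\ref{variation}).

The second bound in (\ref{bounds}) follows from (\ref{decay}), and so does the first when $s\geq1$.
Let $s<1$. From $\nu\leq\|\sigma\|_\infty$ and $\int\nu\leq s$ we get $p\leq As^{2/n}$, by splitting the
integral for $U^\nu(x)$ at distance $s^{1/n}$ from $x$. For large $|x|$ we have also
$p\leq As|x|^{2-n}$. Together these prove the first bound.

By (\ref{expansion}) and $u\geq0$,
\[
e(x,s)\leq Q_{x,s}(\nu)+\int u\,(\sigma-\nu)=\te(x,s)+\int\sigma\,\big(b(u)+u(1-\beta(u))\big).
\]
For $t\geq0$ we have $b(t)+t(1-\beta(t))=\int_0^t(1-\beta)\leq\varepsilon$. Finally
$\te(x,\delta)\leq\delta\,U^\sigma(x)$, which tends to zero with $\delta$, so
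$\te(x,s)\leq\int_0^sp\,d\tau$. This proves (\ref{compare}).
\end{proof}

\section{An inequality of Suita type}\label{sec:suita}

We now compare the numbers $H$ and $K$. The pole is placed at the origin, and $W$ need not come from
(\ref{smoothed}).

\begin{theorem}\label{thm:suita}
Let $W\in C_c^\infty(\R^n\setminus\{0\})$, $W\geq0$. Let $g$ and $v$ solve (\ref{linearized}) with
$x=0$, and define $H$ and $K$ by (\ref{HK}). Then $H\geq0$ and
\begin{equation}\label{suita}
K\geq n(n-2)\,H^{q}.
\end{equation}
\end{theorem}

\begin{remark}
Think of $W$ as zero in a domain and very large outside it. Then $g$ is close to the Dirichlet Green's
function, $H$ to the Robin function (see \cite{BF}), and $K$ to half the Laplacian of the Robin
function. In the plane that Laplacian is a multiple of the Bergman kernel, and the analogue of
(\ref{suita}) is Suita's inequality \cite{Suita,Blocki}. We have not seen (\ref{suita}) stated for
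$n\geq3$. \remend
\end{remark}

The proof needs a few identities from vector calculus. For a vector field $\psi$ and a vector $\xi$, set
\begin{align*}
D\psi&=\big(\Div\psi,\ (\partial_i\psi_j-\partial_j\psi_i)_{i<j}\big),\\
\xi\diamond\psi&=\big(\xi\cdot\psi,\ (\xi_i\psi_j-\xi_j\psi_i)_{i<j}\big),\\
Y(\psi)&=\psi\,\Div\psi-(\psi\cdot\nabla)\psi .
\end{align*}
When $n=3$, $D\psi$ consists of the divergence and the curl. Direct computation gives, for any scalar
function $f$,
\begin{gather}
|\xi\diamond\psi|=|\xi|\,|\psi|,\qquad D(f\psi)=f\,D\psi+\nabla f\diamond\psi,\qquad
Y(f\psi)=f^2\,Y(\psi),\label{algebra1}\\
\Div Y(\psi)=|D\psi|^2-|\nabla\psi|^2,\qquad
\xi\cdot\Big(Y(\psi)+\frac12\nabla|\psi|^2\Big)=\langle\xi\diamond\psi,D\psi\rangle .\label{algebra2}
\end{gather}
The squared divergence is at most $n$ times the squared norm of the symmetric part of $\nabla\psi$.
The rest of $|D\psi|^2$ is twice the squared norm of the antisymmetric part. Hence
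\begin{equation}\label{penrose}
|D\psi|^2\leq n\,|\nabla\psi|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:suita}]
Away from the origin $g$ is smooth and $\Delta g=cWg$. Also $g$ tends to $+\infty$ at the origin and to
zero at infinity. The maximum principle gives $g>0$. Hence $H=\int\Gamma Wg$ is positive unless $W=0$,
in which case $H=K=0$. Replacing $W(y)$ by $r^2W(ry)$ multiplies $H$ by $r^{n-2}$ and $K$ by $r^n$, so
we may assume that $H=1$.

We first express $K$ as an energy. Let $\varphi=U^{Wv}$, so that $v+\varphi=-\nabla\Gamma$. Then
\[
K=\int(v+\varphi)\cdot v\,W=\int W|v|^2+\frac1c\int|\nabla\varphi|^2 .
\]
By (\ref{algebra2}) and (\ref{decay}), $\int|\nabla\varphi|^2=\int|D\varphi|^2$. Away from the origin
$D\nabla\Gamma=0$, so there $D\varphi=-Dv$. With $w=v/(n-2)$ we obtain
\[
cK=(n-2)^2\int_{\R^n\setminus\{0\}}\big(|Dw|^2+cW|w|^2\big).
\]
Since $c=n(n-2)\omega$, what has to be proved is that
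\begin{equation}\label{goal}
\int_{\R^n\setminus\{0\}}\big(|Dw|^2+cW|w|^2\big)\geq n^2\omega .
\end{equation}

We shall find a vector field whose divergence lies below the integrand. Set $G=1+g>1$, and introduce
two functions of $G$,
\[
f=G^q-1,\qquad a=\frac{2q}{q+1}\big(q\,G^{q+1}-(q+1)G^q+1\big).
\]
Primes will denote derivatives with respect to $G$. We have $a(1)=0$ and
\[
a'=2q^2G^{q-1}(G-1),
\]
so $a>0$. On $\R^n\setminus\{0\}$ define
\[
\psi=\frac wf,\qquad\Psi=\nabla G\diamond\psi,\qquad X=a\,Y(\psi)+\frac12\,|\psi|^2\,a'\,\nabla G .
\]
By (\ref{algebra1}) and (\ref{algebra2}),
\begin{equation}\label{divX}
\Div X=a\big(|D\psi|^2-|\nabla\psi|^2\big)+a'\langle\Psi,D\psi\rangle+\frac12\,a''|\Psi|^2
+\frac12\,a'|\psi|^2\Delta G .
\end{equation}

Consider the last term. Writing $G=\exp(2t)$ and using $q\sinh t\leq\sinh qt$, we find
\begin{equation}\label{sinh}
\frac{a'\,g}{2f^2}=\frac{q^2G^{q-1}(G-1)^2}{(G^q-1)^2}=\Big(\frac{q\sinh t}{\sinh qt}\Big)^2\leq1 .
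\end{equation}
As $\Delta G=cWg$, the last term in (\ref{divX}) is at most $cW|w|^2$. In the first term we use
(\ref{penrose}). Since $Dw=fD\psi+f'\Psi$, it follows that
\begin{align*}
|Dw|^2+cW|w|^2-\Div X\geq{}&\Big(f^2-\frac{n-1}{n}\,a\Big)|D\psi|^2\\
&+(2ff'-a')\langle\Psi,D\psi\rangle+\Big(f'^2-\frac12\,a''\Big)|\Psi|^2 .
\end{align*}
Let $Z=G^q-qG+q-1$, which is nonnegative by convexity of $G^q$. Using $(n-1)/n=(q+1)/(2q)$, the three
coefficients become
\[
f^2-\frac{n-1}{n}\,a=G^qZ,\qquad 2ff'-a'=2q\,G^{q-1}Z,\qquad f'^2-\frac12\,a''=q^2G^{q-2}Z .
\]
Therefore
\begin{equation}\label{square}
|Dw|^2+cW|w|^2-\Div X\geq G^{q-2}Z\,|G\,D\psi+q\,\Psi|^2\geq0 .
\end{equation}

It remains to compute the flux of $X$. By (\ref{algebra1}),
\[
X=\frac{a}{f^2}\,Y(w)+\frac{a'}{2f^2}\,|w|^2\,\nabla g .
\]
The quotient $a/f^2$ stays bounded as $G\to1$, because $a$ has a double zero there. For large $|y|$
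the function $g$ is positive and harmonic, so $|\nabla g|\leq Ag/|y|$. In view of (\ref{sinh}) and
(\ref{decay}) we get $X=O(|y|^{3-2n})$. Hence the flux through large spheres tends to zero.

Near the origin, $G-\Gamma=1-U^{Wg}$ is smooth, and it vanishes at the origin because $H=1$. Also
$w-y|y|^{-n}$ is smooth there. Thus $|y|^nf=1+O(|y|^{n-1})$, with gradient $O(|y|^{n-2})$, and
\[
\psi=y+O(|y|^n),\qquad\nabla\psi={\rm Id}+O(|y|^{n-1}).
\]
The two terms of $X$ are of size $O(|y|^{3-2n})$. Replacing $G$ by $\Gamma$ and $\psi$ by $y$ changes
them by a relative error $O(|y|^{n-1})$. Consequently
\begin{align*}
X&=\Big((n-1)\,a(\Gamma)-\frac{n-2}{2}\,\Gamma\,a'(\Gamma)\Big)\,y+O(|y|^{2-n})\\
&=n\,(1-\Gamma^q)\,y+O(|y|^{2-n})=-n\,\frac{y}{|y|^n}+O(|y|^{2-n}).
\end{align*}
The divergence theorem now shows that the integral of $\Div X$ over $\{\delta<|y|<R\}$ tends to
$n^2\omega$ as $\delta\to0$ and $R\to\infty$. Together with (\ref{square}) this proves (\ref{goal}).
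\end{proof}

\section{The energy of harmonic balls}\label{sec:energy}

Combining Lemma~\ref{lem:variation} with Theorem~\ref{thm:suita} we get $\partial_sp\geq0$ and
\begin{equation}\label{wave}
(\partial_sp)^q\leq\frac{\omega\,\sigma(x)}{s}+\frac{\Delta_x\te}{n(n-2)\,s^2},\qquad p=\partial_s\te .
\end{equation}
This is a nonlinear wave inequality for $\te$, with $s$ as time. It is natural to multiply it by the
velocity $p$, and since $p\geq0$ this preserves the inequality. With the right weight in $s$ no
constant is lost.

\begin{theorem}\label{thm:energy}
For every $\sigma\in C_c^\infty(\R^n)$, $\sigma\geq0$, and every $s>0$,
\begin{equation}\label{energy}
\|e(\cdot,s)\|_{q+1}\leq C_n\,s^{1+\theta}\,\|\sigma\|_{1+1/q}^{1/q}.
\end{equation}
\end{theorem}

\begin{proof}
Fix $\varepsilon>0$, and let $p$ and $\te$ be as in Section~\ref{sec:growth}. Set
\[
\lambda=\frac\theta q,\qquad\kappa=\lambda+\theta=\theta\Big(1+\frac1q\Big)=1-\frac1{q^2}.
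\]
For $n=3$ these are $2/9$ and $8/9$. By (\ref{bounds}) the number
\[
M=\sup_{s>0}\,s^{-\theta}\,\|p(\cdot,s)\|_{q+1}
\]
is finite.

Let $\chi\in C_c^\infty(\R^n)$ be radially nonincreasing, with $0\leq\chi\leq1$ and $\chi=1$ near the
origin. Put $\chi_R(x)=\chi(x/R)$ for $R\geq1$. We multiply (\ref{wave}) by $s^\lambda\chi_R\,p$ and
integrate over $\R^n\times(\delta,S)$, where $0<\delta<S$.

To treat the Laplacian, let $F(s)=\int\chi_R|\nabla_x\te|^2\,dx$. Since
$\nabla_xp=\partial_s\nabla_x\te$,
\[
\int\chi_R\,p\,\Delta_x\te\,dx=-\frac12\,F'(s)-\int p\,\nabla\chi_R\cdot\nabla_x\te\,dx .
\]
By (\ref{bounds}), the last integral is at most $As^{1+\theta}R^{2-n}$ in absolute value, and
$0\leq F(s)\leq As^2$. The weight $s^{\lambda-2}$ is decreasing, so an integration by parts gives
\[
-\int_\delta^Ss^{\lambda-2}F'(s)\,ds\leq\delta^{\lambda-2}F(\delta)\leq A\,\delta^\lambda .
\]
The Laplacian thus contributes at most $A\delta^\lambda+AS^\kappa R^{2-n}$. We let $\delta\to0$ and
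$R\to\infty$, use monotone convergence, and then apply H\"older's inequality in $x$. The result is
\begin{equation}\label{integrated}
\int_0^S\!\!\int s^\lambda\,p\,(\partial_sp)^q\,dx\,ds
\leq\omega\int_0^Ss^{\lambda-1}\int\sigma\,p\,dx\,ds
\leq\omega\,\|\sigma\|_{1+1/q}\,M\,\frac{S^\kappa}{\kappa}.
\end{equation}

On the other hand, $p(x,s)\to0$ as $s\to0$ by (\ref{bounds}), so
\[
p(x,S)^{1+1/q}=\Big(1+\frac1q\Big)\int_0^Sp^{1/q}\,\partial_sp\,ds .
\]
We apply H\"older's inequality in $s$. Since $\lambda/(q-1)=1-\kappa$, it gives
\[
p(x,S)^{q+1}\leq\Big(1+\frac1q\Big)^q\Big(\frac{S^\kappa}{\kappa}\Big)^{q-1}
\int_0^Ss^\lambda\,p\,(\partial_sp)^q\,ds .
\]
Integrate in $x$ and insert (\ref{integrated}). As $(1+1/q)/\kappa=1/\theta$ and
$\kappa q=\theta(q+1)$, we arrive at
\[
\|p(\cdot,S)\|_{q+1}^{q+1}\leq\theta^{-q}\,\omega\,\|\sigma\|_{1+1/q}\,M\,S^{\theta(q+1)} .
\]
Taking the supremum over $S$ yields $M^{q+1}\leq\theta^{-q}\omega\|\sigma\|_{1+1/q}M$. Because $M$ is
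finite,
\[
M\leq\theta^{-1}\big(\omega\,\|\sigma\|_{1+1/q}\big)^{1/q}.
\]

By (\ref{compare}) and Minkowski's inequality,
\[
\big\|\big(e(\cdot,s)-\varepsilon\|\sigma\|_1\big)_+\big\|_{q+1}\leq\frac{M\,s^{1+\theta}}{1+\theta}
\leq C_n\,s^{1+\theta}\,\|\sigma\|_{1+1/q}^{1/q}.
\]
The right member does not depend on $\varepsilon$. Letting $\varepsilon\to0$ proves (\ref{energy}).
\end{proof}

\section{The Lieb--Oxford inequality}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma\in C_c^\infty(\R^n)$, $\sigma\geq0$. We integrate (\ref{onsager}) with respect to $P$ and
subtract $\frac12\E(\rho)$. This gives
\[
I(P)\geq\E(\rho,\sigma)-\frac12\,\E(\sigma)-\frac12\,\E(\rho)-\int\rho(x)\,e(x,1)\,dx .
\]
By H\"older's inequality and Theorem~\ref{thm:energy},
\[
I(P)\geq-\frac12\,\E(\rho-\sigma)-C_n\,\|\rho\|_{1+1/q}\,\|\sigma\|_{1+1/q}^{1/q}.
\]
Now let $\sigma\to\rho$ in $L^1\cap L^{1+1/q}$. Then $\E(\rho-\sigma)\to0$ by (\ref{HLS}). Since
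$1+1/q=2-2/n$, the limit is (\ref{main}).
\end{proof}

\begin{remark}
The function $e$ in (\ref{onsager}) does not depend on $N$. The same proof therefore applies when the
number of particles is random with finite mean, that is, to grand canonical states. \remend
\end{remark}

\section{Examples and remarks}\label{sec:examples}

\subsection{Constant density}

Suppose that $\sigma$ equals a constant $\sigma_0>0$ in the ball with centre $x$ and radius $r$, where
$\sigma_0\,\omega r^n=s$. Let $\nu$ be the restriction of $\sigma$ to this ball. By Newton's theorem
the potential (\ref{u}) is nonnegative and vanishes outside the ball, so
$\nu={\rm Bal}(s\delta_x,\sigma)$ by Lemma~\ref{lem:complementarity}. We have
\[
U^\nu(x)=\frac n2\,s\,r^{2-n},\qquad\E(\nu)=\frac{2n}{n+2}\,s^2r^{2-n},
\]
and hence
\[
e(x,s)=C_n\,s^{1+\theta}\,\sigma_0^{1/q}.
\]
For $s=1$ this is the computation of Lieb and Narnhofer.

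Take now $\sigma$ between the characteristic functions of the balls of radii $R$ and $R+1$ around the
origin, and let $R\to\infty$. Then the quotient of the two members of (\ref{energy}) tends to one.
Thus the constant in Theorem~\ref{thm:energy} is optimal.

\subsection{The weights in the Suita inequality}

The choices made in Section~\ref{sec:suita} come from the limiting case of Dirichlet conditions on the
unit sphere. Inside the unit ball one then has
\[
G=\Gamma,\qquad w=y\,(|y|^{-n}-1),\qquad\psi=y .
\]
Here $H=1$ and $K=n(n-2)$. There is equality in (\ref{penrose}), and the square in (\ref{square})
vanishes. For constant $\sigma$ the harmonic balls are round and $e$ does not depend on $x$, so both
(\ref{wave}) and the two applications of H\"older's inequality in Section~\ref{sec:energy} become
equalities in the limit $\varepsilon\to0$.

\subsection{The remaining gap}

Let $C_{\rm LO}$ be the optimal constant in (\ref{LOintro}). Theorem~\ref{thm:main} and the lower bound
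in \cite{CP,LLS19} give
\[
1.4442\leq C_{\rm LO}\leq1.4508 .
\]
We have not determined $C_{\rm LO}$, nor proved that it is the constant of the uniform electron gas.
Since Theorem~\ref{thm:energy} is sharp, any further gain along these lines must come from
Proposition~\ref{prop:onsager}. Its proof discards the overlaps of the harmonic balls and the energy of
$\sum_i\nu_i-\sigma$, and it does so already when the density is constant. Indeed, the uniform electron
gas and jellium have the same ground state energy \cite{CP,LLS19}, so any value below
(\ref{LNconstant}) would also improve the Lieb--Narnhofer bound for jellium.

\end{document}
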